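\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cst}{\mathrm C^*}
\newcommand{\cstu}{\mathrm C^*_u}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}
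\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Roe algebras and nilpotent groups]{Roe algebras and the quasi-isometric classification of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a real nilpotent Lie algebra $\fg$ we attach a characteristic ideal $\fr(\fg)$, which vanishes if $\fg$ has no `Engel vectors'. We show that:
\begin{enumerate}
\item The Lie algebra $\fg/\fr(\fg)$ is a quasi-isometry invariant of simply connected nilpotent Lie groups. In particular, two such groups which are quasi-isometric are isomorphic as soon as $\fr$ vanishes for one of them.
\item If $\fr$ vanishes for a finitely generated torsion-free nilpotent group, then its Roe algebra determines its real Malcev completion.
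\end{enumerate}
The analytic input is a regularity theorem for Lipschitz functions on balls where their slope is almost maximal. From it we deduce that each of the two Lie algebras is a limit of copies of the other. We end with examples, among them a continuum of groups with the same asymptotic cone.
\end{abstract}
\maketitle

\section{Introduction}

The Roe algebra $\cst(X)$ of a uniformly locally finite metric space $X$ carries exactly the information in the coarse geometry of $X$. For spaces with property A, \v Spakula and Willett showed that it determines $X$ up to coarse equivalence (\cite{SW}), and Braga and Vignati identified its outer automorphisms with the coarse equivalences of $X$ modulo closeness (\cite{BV}). Property A has since been removed from both statements and from their uniform versions (\cite{BBFKVW,MV,V}). When $X$ is a group, what remains is to say which algebraic information this amounts to. For nilpotent groups the expected answer is a long-standing conjecture (see \cite{Co}). Recall that a finitely generated torsion-free nilpotent group is a cocompact lattice in a unique simply connected nilpotent Lie group, its \emph{real Malcev completion}.

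\begin{problem*}[Classification of nilpotent groups]
Are quasi-isometric simply connected nilpotent Lie groups isomorphic? In particular, does the Roe algebra of a finitely generated torsion-free nilpotent group determine its real Malcev completion?
\end{problem*}

Pansu proved that the graded Lie algebra associated with the lower central series is a quasi-isometry invariant (\cite{P1,P2}). This settles the problem in step at most two. In higher step, many groups share one graded algebra, and hence one asymptotic cone. Some of them are separated by their Betti numbers (Shalom, \cite{Sh}), by their real cohomology algebras (Sauer, \cite{Sa}), or by their Dehn functions (Llosa Isenrich, Pallier and Tessera, \cite{LPT}). The mean slopes of a quasi-isometry, which play a role below, are studied in \cite{MST}. The preprint \cite{Das} approaches the problem through integrable measure equivalence. We do not use it, and note that by \cite{DLT} this relation depends only on the graded algebra.

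Our aim is to recover the Lie algebra itself. Let $\fg$ be a real nilpotent Lie algebra. We call $Y\in\fg_\C$ an \emph{Engel vector} if there are nonzero $\lambda\in\fg_\C^*$ and $T\in\fg_\C$ such that
\[
[a,[b,Y]]=\lambda(a)\lambda(b)\,T\quad\text{for all }a,b\in\fg_\C .
\]
The model is the vector $Y$ in the Engel algebra $[X,Y]=Z$, $[X,Z]=T$. If there is no Engel vector, $\fg$ is \emph{Engel-free}. Every $\fg$ has a smallest ideal $\fe(\fg)$ with Engel-free quotient (Lemma~\ref{L:ideal}). We let $\fw(\fg)$ be the preimage in $\fg$ of the second centre of $\fg/\fe(\fg)$, and we put
\[
\fr(\fg)=\big[\fw(\fg),\ \fw(\fg)\cap[\fg,\fg]\big].
\]
This ideal lies in $\fe(\fg)$, so it vanishes for Engel-free algebras. It vanishes for many others as well (see \S\ref{S:examples}). The following is proved in \S\ref{S:degen}.

\begin{theoremi}\label{T:A}
Let $G$ and $H$ be quasi-isometric simply connected nilpotent Lie groups, with Lie algebras $\fg$ and $\fh$. Then
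\[
\fg/\fr(\fg)\cong\fh/\fr(\fh).
\]
In particular, if $\fr(\fg)=0$, then $G$ and $H$ are isomorphic.
\end{theoremi}

In the last statement nothing is assumed about $H$. Nothing is assumed about the bi-Lipschitz maps of the asymptotic cone either: the cone may have Euclidean and Heisenberg factors, and $G$ may be a central product with Heisenberg groups. For Roe algebras and uniform Roe algebras we obtain the following (see \S\ref{S:Roe}).

\begin{theoremi}\label{T:B}
Let $\Gamma$ and $\Lambda$ be finitely generated torsion-free nilpotent groups with real Malcev completions $G$ and $H$, and suppose that $\fr(\fg)=0$. The following are equivalent:
\begin{enumerate}
\item $\cst(\Gamma)\cong\cst(\Lambda)$,
\item $\cstu(\Gamma)$ and $\cstu(\Lambda)$ are Morita equivalent, and
\item $G\cong H$.
\end{enumerate}
\end{theoremi}

We do not solve the problem in full. For a model filiform algebra, for instance, $\fr(\fg)=[\fg,[\fg,\fg]]$, and Theorem~\ref{T:A} adds nothing to Pansu's theorem.

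Passing to the asymptotic cone approximates a quasi-isometry on a ball of radius $R$ with an error $o(R)$. This is too coarse to distinguish a group from its graded group. The main step towards Theorem~\ref{T:A} is an approximation with subpolynomial error, which is proved in a more precise form as Theorem~\ref{T:approx}.

\begin{theoremi}\label{T:C}
Let $f\colon G\to H$ be a quasi-isometry of simply connected nilpotent Lie groups, let $W=\exp\fw(\fh)$, and let $\eps>0$. For arbitrarily large $R$ there are $g_0\in G$ and a homomorphism $\varphi\colon G\to H/W$ such that
\[
d\big(f(g_0)^{-1}f(g_0g)W,\ \varphi(g)\big)\le R^\eps\quad\text{whenever }d(e,g)\le R .
\]
\end{theoremi}

We prove this by descending the upper central series. At each step the discrepancy between $f$ and a homomorphism solves a linear system of finite type, up to a quadratic error. Engel vectors are the obstruction to finite type; this is a variant of the criteria of Tanaka, Ottazzi, and Doubrov and Radko (\cite{Ta,Ot,DR}). For a general Lipschitz map the quadratic error is as large as the linear terms. We overcome this by working on a ball where the slope is almost maximal, an idea borrowed from Preiss (\cite{Pr}; see also \cite{BJLPS}). We then average the Maurer--Cartan equation of $f$, using a div-curl identity in the spirit of \cite{Sa}. The result is an isomorphism with a small perturbation of the target, and a dimension count for orbits finishes the proof.

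Section~\ref{S:prelim} fixes notation. The regularity theorem is proved in \S\ref{S:reg} and the linear system is studied in \S\ref{S:linear}. They are combined in \S\ref{S:main}, and \S\ref{S:app} contains Theorem~\ref{T:B} and examples.

\section{Notation and preliminaries}\label{S:prelim}

Lie algebras are real, finite-dimensional and nilpotent, and Lie groups are simply connected. The lower and upper central series of $\fg$ are $\fg=\fg^1\supseteq\fg^2\supseteq\cdots$ and $0=\fz_0\subseteq\fz_1\subseteq\cdots$. We often use that $[\fg^i,\fz_j]\subseteq\fz_{j-i}$. Vector spaces carry fixed Euclidean norms, and the \emph{size} of a group element is the norm of its logarithm.

\subsection{The ideal $\fr(\fg)$}

Given a linear map $\beta\colon\bigwedge^2(\fk/\fk^2)\to\fz_1(\fk)\cap\fk^2$, let $\fk_\beta$ be the vector space $\fk$ with the bracket $[a,b]+\beta(a,b)$. Brackets with elements of $\fk^2$ are the same in $\fk$ and in $\fk_\beta$, and so are all double brackets. Hence $\fk_\beta$ is a nilpotent Lie algebra, and it has the same Engel vectors as $\fk$.

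\begin{lemma}\label{L:ideal}
Let $\fg$ be a Lie algebra.
\begin{enumerate}
\item There is a smallest ideal $\fe(\fg)$ with Engel-free quotient, and $\fr(\fg)\subseteq\fe(\fg)\subseteq\fg^3$.
\item A surjective homomorphism $\fg\to\fk$ maps $\fr(\fg)$ into $\fr(\fk)$.
\item If $\fk=\fg/\fr(\fg)$, then $\fr(\fk_\beta)=0$ for every $\beta$ as above.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that $\fg$ is Engel-free if it has ideals $I$ and $J$ with $I\cap J=0$ and Engel-free quotients. Let $Y$ be an Engel vector, with data $\lambda$ and $T$. We may assume that $T\notin I_\C$. For $a\in I$ we have $\lambda(a)\lambda(b)T\in I_\C$, so $\lambda$ vanishes on $I$. Thus $Y$ gives an Engel vector of $\fg/I$, a contradiction. The inclusions hold because $\fg/\fg^3$ is Engel-free and the second centre commutes with the commutator ideal.

(2) The preimage of $\fe(\fk)$ has Engel-free quotient, so $\fe(\fg)$ is mapped into $\fe(\fk)$. The same follows for $\fw$, and then for $\fr$.

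(3) The image of $\fe(\fg)$ lies in $\fk^2$, so it is an ideal of $\fk_\beta$. The quotient has the same double brackets as $\fg/\fe(\fg)$, and so it is Engel-free. Therefore $\fe(\fk_\beta)$ and $\fw(\fk_\beta)$ lie in the images of $\fe(\fg)$ and $\fw(\fg)$. Since $\fk_\beta^2\subseteq\fk^2$, it follows that $\fr(\fk_\beta)$ lies in the image of $\fr(\fg)$, which is zero.
\end{proof}

\subsection{Calculus on a free nilpotent group}

Let $F$ be a free nilpotent Lie group whose Lie algebra $\ff$ has generators $X_1,\dots,X_d$, viewed as left-invariant vector fields. For a word $I=(i_1,\dots,i_N)$ we write $X^I=X_{i_1}\cdots X_{i_N}$ and $|I|=N$. The enveloping algebra $\cU$ of $\ff$ is graded by word length. We denote the dilations of $F$ by $\delta_t$, the Carnot--Carath\'eodory distance from $e$ to $p$ by $|p|$, closed balls by $B(p,t)$, and the abelianisation $F\to\R^d$ by $q\mapsto\bar q$. We put $B_t=B(e,t)$ and normalise Haar measure so that $B_1$ has measure $1$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are always taken over $B_1$. Degrees of polynomials on $F$ refer to the dilations.

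Let $u$ be a function on $F$ with values in a Euclidean space $E$. We give $\nabla u=(X_iu)_i\in\mathrm{Hom}(\R^d,E)$ the Hilbert--Schmidt norm. The function is \emph{affine} if $u(q)=c+S\bar q$, and then $S=\nabla u$ is its \emph{slope}. We put
\[
u_{p,t}(q)=t^{-1}u(p\,\delta_tq)\quad\text{and}\quad\osc_u(p,t)=\min_{a\text{ affine}}\ \sup_{B_1}|u_{p,t}-a| .
\]
A minimiser $a$ is a \emph{best approximant} at $(p,t)$. For $N\ge2$ we use the seminorm
\[
[u]_N=\sup\Big|\int u\,X^I\psi\Big| ,
\]
where $|I|=N$ and $\psi$ ranges over the test functions in the interior of $B_1$ with $|X^J\psi|\le1$ for $|J|\le2N$. It vanishes on affine functions. Fix a smooth $\chi\ge0$ with integral $1$ which is supported in $B_3$ and positive on $B_2$, and let
\[
S_u(p,t)=\int\chi\,\nabla u_{p,t}\quad\text{and}\quad u^\rho(p)=\int\chi(q)\,u(p\,\delta_\rho q)\,dq .
\]

\begin{lemma}\label{L:test}
A test function has the form $\sum_{|I|=N}X^I\psi_I$, for test functions $\psi_I$, if and only if it is orthogonal to the polynomials of degree less than $N$. Consequently, a distribution killed by all $X^I$ with $|I|=N$ is a polynomial.
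\end{lemma}

\begin{proof}
Let $\cD=C_c^\infty(F)$ and let $\cD_N$ be the space of such sums. A test function with integral zero is the divergence of a compactly supported vector field. Left-invariant fields are divergence-free and are generated by the $X_i$, so $\cD=\R\chi+\cD_1$. By iteration, $\cD=\cU_{<N}\chi+\cD_N$. By the Poincar\'e--Birkhoff--Witt theorem, $\cU_{<N}$ has the same dimension as the space of polynomials of degree less than $N$. As $\cD_N$ is orthogonal to that space, the lemma follows.
\end{proof}

If $|\nabla u|\le L$, then $|u-u^\rho|\le3L\rho$ and $|X^Iu^\rho|\le C_IL\rho^{1-|I|}$ for $|I|\ge1$. Differentiating $u^\rho$ puts a right-invariant derivative on $\chi$, and the result has integral zero. So Lemma~\ref{L:test} gives a matrix-valued test function $\Psi$ such that, for all $u$ and all constant $A$,
\begin{equation}\label{E:kernel}
\nabla u^\rho(p)-A=\int\Psi(q)\big(\nabla u(p\,\delta_\rho q)-A\big)\,dq .
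\end{equation}
We use Jerison's Poincar\'e inequality $\|u-\int_{B_1}u\|_2\le C\|\nabla u\|_2$ (\cite{J}). We also use that a sequence $(u_k)$ with $u_k$ and $\nabla u_k$ bounded in $L^2_{\mathrm{loc}}$ is precompact in $L^2_{\mathrm{loc}}$. This holds because $u_k-u_k^\rho=O(\rho)$ in $L^2_{\mathrm{loc}}$, as one sees by integrating along horizontal paths.

\subsection{Quasi-isometries}\label{S:QI}

Let $f\colon G\to H$ be a quasi-isometry for left-invariant Riemannian metrics. After moving $f$ a bounded distance, we may assume that it is smooth with bounded differential. Indeed, given points $h_i\in H$ and weights $\theta_i$ with sum $1$, induction on the centre shows that $\sum\theta_i\log(h^{-1}h_i)=0$ has a unique solution $h$, which is polynomial in the data and left-equivariant (cf.\ \cite{BK}). Apply this to the values of $f$ on a net, weighted by a uniformly smooth partition of unity.

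Take $F$ as above, with $d=\dim\fg/\fg^2$ and with step at least the steps of $G$ and $H$. Fix a surjective homomorphism $F\to G$. We regard functions on $G$, including $f$, as functions on $F$. If $u$ comes from $G$, then so does $u^\rho$.

\begin{lemma}\label{L:onto}
Let $V$ be a quotient of $\fh/\fh^2$ and let $\bar f\colon F\to V$ be induced by $f$. Suppose that, on balls of radii $R_\nu\to\infty$, the map $\bar f$ is within $o(R_\nu)$ of affine functions with slopes $a_\nu$. Then $(a_\nu)$ is bounded, and each of its limit points maps $\R^d$ onto $V$.
\end{lemma}

\begin{proof}
The map $\bar f$ is Lipschitz. Moreover, there is $C$ such that $\bar f(B(p,R))$ is always $C$-dense in the ball of radius $R/C$ around $\bar f(p)$, since each of the maps $F\to G\to H\to V$ has this property.
\end{proof}

We often work with sequences indexed by $\nu$, drop the index, and pass to subsequences. If $R=R_\nu\to\infty$, a quantity \emph{is $R^{o(1)}$} if, for every $\eps>0$, its norm is eventually at most $R^\eps$. The H\"ormander--\L ojasiewicz inequality (\cite{H}) says that, for a real polynomial map $P$ with zero set $Z$, there are $a,b,C>0$ with $\min\{1,\operatorname{dist}(x,Z)\}^a\le C(1+|x|)^b|P(x)|$ for all $x$. We use it in the following form.

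\begin{lemma}\label{L:Loj}
If $x_\nu$ is $R^{o(1)}$ and $|P(x_\nu)|\le R^{-c}$ for some $c>0$, then there is $c'>0$ such that, for large $\nu$, $P$ has a zero within $R^{-c'}$ of $x_\nu$.\qed
\end{lemma}

\section{Regularity at an almost maximal slope}\label{S:reg}

This section concerns only functions on $F$. Fix $N\ge2$ and $\alpha\in[1/2,1)$. Given $R,\ell>0$, let
\[
w_\ell(p,t)=\Big(\frac{\ell+|p|^2/R}{t}\Big)^\alpha+\Big(\frac tR\Big)^\alpha ,
\]
and call $(p,t)$ \emph{$\ell$-admissible} if $\ell+|p|^2/R\le t\le R/100$. In this case $B(p,3t)\subseteq B_R$. The term $|p|^2/R$ serves to keep our blow-ups away from the boundary of $B_R$.

\begin{theorem}\label{T:reg}
Given $L,C_0,\eta>0$, there are $\sigma,C>0$ with the following property. Let $y\colon F\to E$ satisfy $|\nabla y|\le L$, let $|A|\le L$, and let $R,n\ge1$. Suppose that
\begin{equation}\label{E:top}
|y(q)-y(e)-A\bar q|\le\sigma R\quad\text{on }B_R .
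\end{equation}
Suppose also that, whenever $B(p,3t)\subseteq B_R$ and $a$ is affine with $|\nabla a-A|\le\eta$,
\begin{align}
\|\nabla y_{p,t}-A\|_2^2&\le C_0\langle A,\,A-S_y(p,t)\rangle+\sigma+n/t,\label{E:Cacc}\\
[y_{p,t}]_N&\le L\,\|y_{p,t}-a\|_2\,\|\nabla(y_{p,t}-a)\|_2+n/t.\label{E:quad}
\end{align}
Let $\ell=n/\sigma$. Then, at every $\ell$-admissible $(p,t)$, we have $\osc_y(p,t)\le Cw_\ell(p,t)$ and the best approximants have slope within $\eta$ of $A$.
\end{theorem}

The proof needs two lemmas. The first is a Schauder estimate, which we prove by scaling as in \cite{Si}.

\begin{lemma}\label{L:Schauder}
There are $\eps,C>0$, independent of $R$, $\ell$ and $\Lambda$, with the following property. Suppose that $|\nabla u|\le\Lambda$ on $B_R$ and that
\[
[u_{p,t}]_N\le\eps\osc_u(p,t)+\Lambda w_\ell(p,t)
\]
for all $\ell$-admissible $(p,t)$. Then $\osc_u(p,t)\le C\Lambda w_\ell(p,t)$ whenever $B(p,t)\subseteq B_R$.
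\end{lemma}

\begin{proof}
Take $\Lambda=1$ and write $w=w_\ell$. Since $\osc_u\le1$ and $w\ge(\ell/R)^{\alpha/2}$, the supremum $Q$ of $\osc_u/w$ is finite. If the lemma fails, there is a sequence of examples with $\eps\to0$ and $Q\to\infty$. Pick $(p,t)$ with $\osc_u(p,t)\ge Qw(p,t)/2$. Then $w(p,t)\to0$. For all $q\in F$ and $s>0$,
\[
w(p\,\delta_tq,st)\le C(1+|q|)^{2\alpha}\max\{s,s^{-1}\}^\alpha\,w(p,t).
\]
Thus, for fixed $q$ and $s$, the pair $(p\,\delta_tq,st)$ is eventually admissible.

Let $a$ be a best approximant at $(p,t)$ and let $v=(u_{p,t}-a)/\osc_u(p,t)$. On balls exhausting $F$ we have
\[
\osc_v(q,s)\le C(1+|q|)^{2\alpha}\max\{s,s^{-1}\}^\alpha .
\]
Compare best approximants on consecutive dyadic balls. This shows that the functions $v$ are locally uniformly $(1-\alpha)$-H\"older and satisfy $|v(q)|\le C(1+|q|)^{1+\alpha}$. A locally uniform limit $v_\infty$ has $\osc_{v_\infty}(e,1)=1$, and the hypothesis gives $[(v_\infty)_{e,s}]_N=0$ for all $s$. By Lemma~\ref{L:test}, $v_\infty$ is a polynomial. By its growth it is affine, a contradiction.
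\end{proof}

The second lemma is a Liouville theorem.

\begin{lemma}\label{L:Liouville}
Let $v\colon F\to E$ be Lipschitz with $|v(q)|\le C(1+|q|)^{1/2}$, let $A\in\mathrm{Hom}(\R^d,E)$, and let $x(t)=-\langle A,S_v(e,t)\rangle$. Suppose that for all $t\ge1$,
\[
\|\nabla v_{e,t}\|_2^2\le Cx(t)\quad\text{and}\quad[v_{e,t}]_N\le Cx(t)^{1/2}\inf_{c\in E}\|v_{e,t}-c\|_2 .
\]
Then $v$ is constant.
\end{lemma}

\begin{proof}
We begin with an estimate which only uses sublinear growth.

\begin{claim}\label{C:tele}
There is $s_0\ge1$ such that $|S_v(e,t)|\le C\sum_{j\ge0}[v_{e,2^js_0t}]_N$ for all $t$.
\end{claim}

\begin{proof}
By scaling, assume that $t=1$. For a test function $\psi$, let $\psi_{(s)}$ be its dilate by the factor $s$, normalised to preserve integrals. Put $\psi_0=\chi$. In a fixed finite-dimensional space of test functions, choose a bounded sequence $(\psi_j)$ such that $\chi_j=(\psi_j)_{(2^j)}$ has the same moments of degree less than $N$ as $\chi$. This is possible since the required moments of $\psi_j$ are bounded.

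By Lemma~\ref{L:test}, $\psi_j-(\psi_{j+1})_{(2)}=\sum_{|I|=N}X^I\psi_{j,I}$, where the $\psi_{j,I}$ again form a bounded subset of a finite-dimensional space. If they are supported in the interior of $B_{s_0}$, integration by parts gives
\[
\Big|\int(\chi_j-\chi_{j+1})\nabla v\Big|\le C[v_{e,2^js_0}]_N .
\]
Since $v$ grows sublinearly, $\int\chi_j\nabla v\to0$. Now sum over $j$.
\end{proof}

Suppose that $v$ is not constant. Then $x(t)>0$ for large $t$, while $x(t)=O(t^{-1/2})$ by integration by parts. Let $t_k$ maximise $t^{1/4}x(t)$ on $[k,\infty)$, and put $x_k=x(t_k)>0$. The hypotheses and the Poincar\'e inequality give
\begin{equation}\label{E:dom}
\|\nabla v_{e,st_k}\|_2^2+[v_{e,st_k}]_N\le Cx(st_k)\le Cs^{-1/4}x_k\quad\text{for }s\ge1 .
\end{equation}
So, for suitable constants $c_k$, a subsequence of $x_k^{-1/2}(v_{e,t_k}-c_k)$ converges in $L^2_{\mathrm{loc}}$ to a function $u$. As $x_k\to0$, \eqref{E:dom} shows that $u$ is a polynomial. It also shows that the mean of $|\nabla u|^2$ on $B_s$ tends to $0$ as $s\to\infty$. Hence $u$ is constant.

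The second hypothesis now gives $[v_{e,st_k}]_N=o(x_k)$ for each fixed $s\ge1$. By Claim~\ref{C:tele}, \eqref{E:dom} and dominated convergence, $x_k\le|A|\,|S_v(e,t_k)|=o(x_k)$. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reg}]
Let $D(p,t)=\sup_{q\in B_3}|y_{p,t}(q)-y_{p,t}(e)-A\bar q|$. Let $(p,t)$ be $\ell$-admissible, so that $n/t\le\sigma$, and let $a$ be a best approximant. Then $|\nabla a-A|\le CD(p,t)$, and \eqref{E:Cacc} gives $\|\nabla y_{p,t}-A\|_2^2\le CD(p,t)+2\sigma$. Let $\eps$ be as in Lemma~\ref{L:Schauder}. By \eqref{E:quad}, there is $\kappa>0$ such that, if $\sigma\le\kappa$ and $D(p,t)\le\kappa$, then
\begin{equation}\label{E:good}
|\nabla a-A|\le\eta\quad\text{and}\quad[y_{p,t}]_N\le\eps\osc_y(p,t)+n/t .
\end{equation}
As $n/t\le w_\ell(p,t)$, Lemma~\ref{L:Schauder} reduces us to showing that, for small $\sigma$, we have $D\le\kappa$ at all $\ell$-admissible pairs.

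Suppose this fails along a sequence of examples with $\sigma\to0$ and $A$ convergent. Among the $\ell$-admissible pairs with $D>\kappa$, pick $(p,r)$ with $r$ at least half of the supremum of the radii. By \eqref{E:top}, $D(p,t)\le2\sigma R/t$ for $t\le R/100$, and so $r/R\to0$. Every $3r$-admissible pair is $\ell$-admissible and has $D\le\kappa$, so it satisfies \eqref{E:good}. Apply Lemma~\ref{L:Schauder} with $3r$ in place of $\ell$. Since $|p|^2/R\le r$, we get
\[
\osc_y(p,t)\le C\big((r/t)^\alpha+(t/R)^\alpha\big)\quad\text{for }t\le R/2 .
\]
Fix $\theta\in(0,1/100)$. A best approximant at $(p,\theta R)$ has slope within $C\sigma/\theta$ of $A$. Summing over dyadic scales, a best approximant at $(p,t)$ with $r\le t\le\theta R$ has slope within $C((r/t)^\alpha+\theta^\alpha+\sigma/\theta)$ of $A$.

Let $v$ be a locally uniform limit of the functions $y_{p,r}(q)-y_{p,r}(e)-A\bar q$. Then $v(e)=0$ and $\sup_{B_3}|v|\ge\kappa$. Letting $\sigma\to0$ and then $\theta\to0$ in the last two estimates, we obtain $|v(q)|\le C(1+|q|)^{1-\alpha}$. With $x(t)$ as in Lemma~\ref{L:Liouville}, \eqref{E:Cacc} gives
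\[
\limsup\|\nabla y_{p,tr}-A\|_2^2\le C_0x(t)\quad\text{for }t\ge1 .
\]
This yields the first hypothesis of that lemma by weak lower semicontinuity. It yields the second by \eqref{E:quad}, applied with $\nabla a=A$. So $v$ is constant, a contradiction.
\end{proof}

Hypotheses \eqref{E:top} and \eqref{E:Cacc} can be arranged for any Lipschitz function, by moving to a smaller ball and smoothing.

\begin{lemma}\label{L:ball}
Consider sequences of functions $y\colon F\to E$ with $|\nabla y|\le L$, of radii $R\to\infty$, and of numbers $n=R^{o(1)}$. There are balls $B(p',3R')\subseteq B_R$ with $R'\to\infty$ and $n=R'^{\,o(1)}$, slopes $A$ with $|A|\le L$, and numbers $1\le\rho_0=R'^{\,o(1)}$ with the following property. If $\rho/\rho_0\to\infty$ and $\rho/R'\to0$, then $u=y^\rho$ satisfies:
\begin{enumerate}
\item $\|\nabla u_{p,t}-A\|_2^2\le C_0\langle A,A-S_u(p,t)\rangle+o(1)+C\rho/t$, uniformly for $B(p,3t)\subseteq B(p',3R')$, and
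\item $\|\nabla u_{p',R'}-A\|_2\to0$, and $u_{p',R'}(q)-u_{p',R'}(e)-A\bar q\to0$ uniformly on $B_1$.
\end{enumerate}
The constants $C_0$ and $C$ do not depend on $\nu$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1/2)$ and start from $(p_0,t_0)=(e,R/100)$. If some $q\in B(p_j,3t_j)$ satisfies
\[
|S_y(q,t_j^\delta)|^2>|S_y(p_j,t_j)|^2+\delta ,
\]
let $(p_{j+1},t_{j+1})=(q,t_j^\delta)$. The process stops after at most $L^2/\delta$ steps, at a pair $(p',R')$. Put $A=S_y(p',R')$ and $\rho_0=R'^{\,\delta}$. If $\delta=\delta_\nu$ tends to $0$ slowly enough, then $R'\to\infty$, $n=R'^{\,o(1)}$ and $B(p',3R')\subseteq B_R$. On this ball, the function $S=S_y(\cdot,\rho_0)$ satisfies $|S|^2\le|A|^2+\delta$, that is,
\begin{equation}\label{E:onesided}
|S-A|^2\le2\langle A,A-S\rangle+\delta .
\end{equation}

Since $\Psi$ is smooth, replacing $\nabla y$ by $S$ in the formula \eqref{E:kernel} for $\nabla y^\rho$ causes an error $O(\rho_0/\rho)$. So, for $t\ge C\rho$, the mean of $|\nabla u-A|^2$ on $B(p,t)$ is at most $o(1)$ plus a constant times the mean of $|S-A|^2$ on $B(p,2t)$. As $\chi$ is positive on $B_2$, \eqref{E:onesided} bounds this by
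\[
C_0\Big\langle A,\,A-\int\chi(q)S(p\,\delta_tq)\,dq\Big\rangle+o(1).
\]
The integral is $S_u(p,t)+O(\rho/t)$. This proves (1), which is trivial for $t\le C\rho$. Taking $(p,t)=(p',R')$ gives the first part of (2). The second follows from the Poincar\'e inequality and equicontinuity.
\end{proof}

\section{A linear system of finite type}\label{S:linear}

In this section, $\fk$ is an Engel-free Lie algebra and $m\ge3$. Let $W_1=\fz_m$ and $W_{j+1}=[\fk,W_j]$. Then $W_j\subseteq\fk^j\cap\fz_{m-j+1}$ and $[\fk^i,W_j]\subseteq W_{i+j}$. For $1\le j\le m$, put
\[
M_j=W_j/(W_j\cap\fz_{m-j}).
\]
This is a quotient of $W_j/W_{j+1}$, and we have $M_1=\fz_m/\fz_{m-1}$ and $M_m=W_m$. The bracket makes $M=\bigoplus_jM_j$ a graded Lie algebra. It also induces maps $\fk\times M_j\to M_{j+1}$, written $(a,v)\mapsto a\cdot v$. Because $[\fk^2,W_j]\subseteq W_{j+2}$ and $[\fz_{m-1},\fk^j]\subseteq\fz_{m-j-1}$, these factor through
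\[
V=\fk/(\fk^2+\fz_{m-1}).
\]
By the definition of the upper central series, no nonzero element of $M_j$ with $j<m$ is killed by all of $V$.

\begin{proposition}\label{P:finite}
Let $a^0\in V^d$ be a tuple which spans $V$. There are $N\ge m$, $C>0$ and a neighbourhood of $a^0$ such that, for all $a$ in this neighbourhood and all smooth $\xi_j\colon B_1\to M_j$,
\[
[\xi_1]_N\le C\sum_{i\le d}\sum_{j<m}\|X_i\xi_{j+1}+a_i\cdot\xi_j\|_1 .
\]
\end{proposition}

\begin{proof}
Grade the free $\cU$-module $\cU\otimes M^*$ by placing $M_j^*$ in degree $m-j$. Let $\cP(a)$ be its quotient by the homogeneous relations
\[
X_i\otimes\mu+1\otimes(\mu\circ a_i),\quad\text{for }\mu\in M_{j+1}^*,\ 1\le j<m .
\]
We show that $\cP=\cP(a^0)$ is finite-dimensional.

First consider $\cP/\ff^2\cP$, a finitely generated module over $\R[X_1,\dots,X_d]$. If it is infinite-dimensional, its complex support contains some $\zeta\neq0$. Hence there is a nonzero $(v_j)\in M_\C$ with
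\[
\zeta_iv_{j+1}+a_i^0\cdot v_j=0\quad\text{for all }i\text{ and all }j<m .
\]
If $v_m=0$, then all $v_j$ vanish by downward induction. So $v_m\ne0$. Since the $a_i^0$ span $V$, there is a nonzero $\lambda\in V_\C^*$ with $b\cdot v_{m-1}=\lambda(b)v_m$ for all $b$. Then $\lambda(a_i^0)=-\zeta_i$, and so $b\cdot v_{m-2}=\lambda(b)v_{m-1}$ as well. As $M_m=W_m$, any lift of $v_{m-2}$ to $(W_{m-2})_\C$ is an Engel vector, a contradiction.

Now descend from $\ff^2$ to $0$ through graded ideals $I\supseteq I'$ with $I=I'\oplus\R T$, where $T$ is homogeneous and central modulo $I'$. Let $P=\cP/I'\cP$ and suppose that $P/TP$ is finite-dimensional. By the graded Nakayama lemma, $P$ is finitely generated over $\R[T]$. So $P/(T-1)P$ is a finite-dimensional representation of $\ff$ on which $T\in\ff^2$ acts as the identity. Taking traces, it is zero. Therefore $P$ is a torsion $\R[T]$-module, and so it is finite-dimensional. By induction, $\cP$ is finite-dimensional.

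Pick $N\ge m$ such that $\cP$ vanishes in degree $N+m-1$. This says that a finite matrix, which depends continuously on $a$, is surjective at $a^0$. So it has uniformly bounded right inverses near $a^0$. Thus, for $|I|=N$ and $\mu\in M_1^*$, the function $X^I(\mu\circ\xi_1)$ is obtained from the functions $X_i\xi_{j+1}+a_i\cdot\xi_j$ by applying elements of $\cU$ of degree at most $2N$ with bounded coefficients. Integrating by parts finishes the proof.
\end{proof}

\section{Proof of the main result}\label{S:main}

Fix a quasi-isometry $f\colon G\to H$ and a surjection $F\to G$ as in \S\ref{S:QI}.

\subsection{Approximation by homomorphisms}

Let $\fk=\fh/\fe(\fh)$, let $K$ be the corresponding group, and let $Z_m=\exp\fz_m(\fk)$. Until Theorem~\ref{T:approx} we view $f$ as a map $F\to K$. Homomorphisms of groups and of their Lie algebras are denoted by the same letter. Since $F$ is free, a homomorphism $\varphi\colon F\to K$ can be prescribed arbitrarily on $X_1,\dots,X_d$. Consider the following statement.

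\begin{itemize}
\item[$(P_m)$] There are sequences of radii $R\to\infty$, of points $p\in F$ and of homomorphisms $\varphi\colon F\to K$ of norm $R^{o(1)}$ such that $\varphi(q)^{-1}f(p)^{-1}f(pq)$ has size $R^{o(1)}$ in $K/Z_m$, uniformly for $q\in B_R$.
\end{itemize}

It holds trivially for large $m$.

\begin{proposition}\label{P:step}
If $m\ge3$, then $(P_m)$ implies $(P_{m-1})$.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{S:linear}. Replacing $f$ by $f(p)^{-1}f(p\,\cdot)$, assume that $p=e$. Choose a linear complement $\fc$ of $\fz_m$ such that $\fk^2=(\fk^2\cap\fc)\oplus(\fk^2\cap\fz_m)$. We may assume that $b_i=\varphi(X_i)$ lies in $\fc$ for all $i$. Let
\[
E=\fz_m/(\fz_{m-1}+(\fz_m\cap\fk^2)).
\]
Let $\Pi\colon\fk\to E$ be the projection which kills $\fc$, and let $\iota\colon E\to\fz_m$ be a linear section. As $\Pi$ kills $\fk^2$, the gradient of $y_0=\Pi\circ\log f$ is bounded independently of $\nu$.

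Define $c\colon F\to\fc$ by $\varphi^{-1}f\equiv\exp c$ modulo $Z_m$. Both $c$ and $\nabla c$ are $R^{o(1)}$ on $B_R$. Apply Lemma~\ref{L:ball} to $y_0$, with an $n$ which bounds $c$, $\nabla c$ and $\varphi$. Choose $\rho=R'^{\,o(1)}$ as allowed there, let $y=y_0^\rho$, and put
\[
g=f\,\exp(-c)\,\exp\iota(y-y_0).
\]
Then $g\equiv\varphi$ modulo $Z_m$. Let $\omega_i=g^{-1}X_ig\in b_i+\fz_m$ be its logarithmic derivatives, and let $z\colon F\to M_1$ be $\log(\varphi^{-1}g)$ modulo $\fz_{m-1}$. Since $M_1$ is central in $\fk/\fz_{m-1}$,
\[
X_iz\equiv\omega_i-b_i\ \ (\mathrm{mod}\ \fz_{m-1})\quad\text{and}\quad\Pi z=y .
\]
After enlarging $n=R'^{\,o(1)}$, we have $1+|\omega_i|+|b_i|\le n$ on $B(p',3R')$.

On $B(p',R')$, the image of $f$ in $V$ is within $o(R')$ of an affine function with slope $(b_i+\iota Ae_i)_i$. By Lemma~\ref{L:onto}, we may assume that these tuples converge in $V^d$ to a spanning tuple $a^0$. Let $N$ be given by Proposition~\ref{P:finite}.

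\begin{claim}\label{C:quad}
There are $\eta,C>0$ such that the following holds for large $\nu$. If $B(p,t)\subseteq B(p',R')$ and $a\colon F\to E$ is affine with $|\nabla a-A|\le\eta$, then
\[
[z_{p,t}]_N\le C\|y_{p,t}-a\|_2\,\|\nabla(y_{p,t}-a)\|_2+Cn^{m+1}/t .
\]
\end{claim}

\begin{proof}
The left-hand side is at most $Cn$, so we may assume that $t\ge n^m$. Let $a_i=b_i+\iota(X_ia)$. If $\eta$ is small, the image of $(a_i)$ in $V^d$ lies in the neighbourhood given by Proposition~\ref{P:finite}. Let $\varphi_a$ be the homomorphism with $\varphi_a(X_i)=a_i$. For an element $k\in Z_m$ to be chosen, define $\fz_m$-valued functions on $B_t$ by
\[
\beta(q)=\log\big(\varphi_a(q)^{-1}\,k\,g(p)^{-1}g(pq)\big)\quad\text{and}\quad\theta_i(q)=\omega_i(pq)-a_i .
\]
The logarithmic derivative of $e^\beta$ along $X_i$ is $\theta_i+(1-e^{-\ad\beta})a_i$. The formula for the differential of $\exp$ therefore gives
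\begin{equation}\label{E:beta}
X_i\beta+[a_i,\beta]=\frac{\ad\beta}{1-e^{-\ad\beta}}\,\theta_i=\theta_i+\tfrac12[\beta,\theta_i]+\cdots .
\end{equation}

Choose complements $W_j=W^{(j)}\oplus W_{j+1}$, write $\beta=\sum_j\beta^{(j)}$, and give $\beta^{(j)}$ weight $j$. The dependence of $\beta^{(j)}$ on $k$ is triangular: the $j$-th component of $\log k$ is added to it, and the later components do not affect it. So we can choose $k$ such that each $\beta^{(j)}$ has mean zero on $B_t$. By \eqref{E:beta}, $X_i\beta^{(j+1)}$ is a polynomial in the components of $\beta$, of weighted degree at most $j$ and with coefficients $O(n)$. By induction, $|\beta^{(j)}|\le C(nt)^j$ on $B_t$.

For $q\in B_1$, let $\xi_j(q)$ be the image of $t^{-j}\beta^{(j)}(\delta_tq)$ in $M_j$. Then $\xi_1-z_{p,t}$ is affine. Keeping only the terms of top weight in \eqref{E:beta}, we obtain
\begin{equation}\label{E:xi}
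X_i\xi_{j+1}+a_i\cdot\xi_j=Q_{ij}+O(n^m/t)\quad\text{for }1\le j<m .
\end{equation}
Here $Q_{ij}$ is a fixed linear combination of the brackets
\[
[\xi_{l_1},[\dots,[\xi_{l_r},X_i\xi_1]\dots]],\quad\text{with }r\ge1\text{ and }l_1+\dots+l_r=j .
\]

The $\xi_j$ need not be bounded independently of $\nu$, but the components which enter $Q_{ij}$ are. To see this, let $M^0_j$ be the image of $W_j\cap\fk^{j+1}$ in $M_j$. The sum $M^0=\bigoplus_jM_j^0$ is invariant under $V$. It is central in $M$, because $[\fk^{j+1},W_l]\subseteq W_{j+l+1}$. Let $\xi_j'$ be the image of $\xi_j$ in $M_j/M_j^0$. Then $Q_{ij}$ depends only on the $\xi_l'$ and on $\nabla\xi_1'$.

Now $M_1/M_1^0=E$, and $\xi_1'$ is $y_{p,t}-a$ minus its mean. So $\xi_1'$ and $\nabla\xi_1'$ are bounded independently of $\nu$. Reading \eqref{E:xi} modulo $M^0$ and using that the means vanish, we see by induction that $|\xi_j'|\le C$ for all $j$. A second induction, using the Poincar\'e inequality, gives $\|\xi_j'\|_2\le C\|\xi_1'\|_2+Cn^m/t$. Consequently,
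\[
\|Q_{ij}\|_1\le C\|\xi_1'\|_2\,\|\nabla\xi_1'\|_2+Cn^m/t .
\]
As $\|\xi_1'\|_2\le\|y_{p,t}-a\|_2$, the claim follows from \eqref{E:xi} and Proposition~\ref{P:finite}.
\end{proof}

Fix $\alpha\in[1/2,1)$. Since $y=\Pi z$, Claim~\ref{C:quad} gives \eqref{E:quad} for $y$. Lemma~\ref{L:ball} gives \eqref{E:top} and \eqref{E:Cacc}. So Theorem~\ref{T:reg} applies on $B(p',R')$ for large $\nu$, with $p'$ as the origin and with $\ell=R'^{\,o(1)}$. We insert its conclusion into Claim~\ref{C:quad}, taking for $a$ a best approximant of $y$. This gives $[z_{p,t}]_N\le Cw_\ell(p,t)$ at all $\ell$-admissible pairs.

Apply Lemma~\ref{L:Schauder} to $z$, with $\Lambda=Cn$. At the radius $t=\sqrt{\ell R'}$ it yields
\[
\osc_z(p',t)\le Cn(\ell/t)^\alpha .
\]
Hence there is a slope $s$ of norm $O(n)$ such that
\[
|z(p'q)-z(p')-s\bar q|\le t^{1-\alpha+o(1)}\quad\text{for }q\in B_t .
\]
Let $\varphi'$ send $X_i$ to $b_i$ plus a lift of $se_i$. Modulo $Z_{m-1}$,
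\[
g(p')^{-1}g(p'q)\equiv\varphi'(q)\exp\big(z(p'q)-z(p')-s\bar q\big).
\]
On this ball $f=gh$, where $h$ has size $t^{o(1)}$. Conjugating $\varphi'$ by $h(p')^{-1}$, we obtain the estimate of $(P_{m-1})$ with $t^{1-\alpha+o(1)}$ in place of $t^{o(1)}$. Since $\alpha<1$ was arbitrary, a diagonal sequence gives $(P_{m-1})$.
\end{proof}

The following contains Theorem~\ref{T:C}.

\begin{theorem}\label{T:approx}
Let $W=\exp\fw(\fh)$. There are sequences of radii $R\to\infty$, of points $p\in F$ and of homomorphisms $\varphi\colon G\to H/W$ of norm $R^{o(1)}$ such that $\varphi(q)^{-1}f(p)^{-1}f(pq)$ has size $R^{o(1)}$ in $H/W$, uniformly for $q\in B_R$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:step}, $(P_2)$ holds. As $K/Z_2=H/W$, this is the statement with homomorphisms defined on $F$. Let $X$ be a unit vector in the kernel of $\ff\to\fg$. We have $\exp(tX)\in B_R$ for $t=R/C$, and $f(p\exp(tX))=f(p)$. Therefore $|\varphi(X)|\le R^{-1+o(1)}$. By Lemma~\ref{L:Loj}, $\varphi$ is within $R^{-c}$ of a homomorphism which factors through $G$, for some $c>0$. The group operations are polynomial, so the two homomorphisms are a bounded distance apart on $B_{R^{c'}}$ if $c'>0$ is small. Replace $R$ by $R^{c'}$.
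\end{proof}

\subsection{Degenerations}\label{S:degen}

From now on, let $\fk=\fh/\fr(\fh)$ and let $\fw$ be the image of $\fw(\fh)$ in $\fk$. Then $[\fw,\fw\cap\fk^2]=0$. So the bracket on $\fw$ factors through $E=\fw/(\fw\cap\fk^2)$, and $[\fw,\fw]$ is central in $\fk$ by the Jacobi identity.

\begin{proposition}\label{P:average}
There are linear maps $D_\nu\colon\fg\to\fk$ and $b_\nu\colon\bigwedge^2(\fg/\fg^2)\to[\fw,\fw]$ such that $b_\nu\to0$ and
\begin{equation}\label{E:hom}
D_\nu[X,Y]=[D_\nu X,D_\nu Y]+b_\nu(X,Y)\quad\text{for all }X,Y\in\fg ,
\end{equation}
and such that the induced maps $\fg/\fg^2\to\fk/\fk^2$ converge to a surjection.
\end{proposition}

\begin{proof}
View $f$ as a map into the group of $\fk$. Take $R$, $p$ and $\varphi$ from Theorem~\ref{T:approx}, and assume as before that $p=e$ and $f(e)=e$. Choose a complement $\fc$ of $\fw$ with $\fk^2=(\fk^2\cap\fc)\oplus(\fk^2\cap\fw)$. Let $\Pi\colon\fk\to E$ be the projection which kills $\fc$, and let $y=\Pi\circ\log f$.

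Define $c\colon G\to\fc$ by $\varphi^{-1}f\equiv\exp c$ modulo $\exp\fw$, and let $\omega$ be the logarithmic derivative of $f\exp(-c)$. This is a smooth $\fk$-valued $1$-form on $G$. It is $R^{o(1)}$ on the image of $B_R$, it is congruent to $\varphi$ modulo $\fw$, and $\Pi\omega=dy$. For $X,Y\in\fg$, the Maurer--Cartan equation reads
\[
\omega([X,Y])=[\omega(X),\omega(Y)]+X\omega(Y)-Y\omega(X).
\]

Apply Lemma~\ref{L:ball} to $y$, with an $n$ which bounds $\omega$ and $c$, and take $\rho=\sqrt{R'}$. For a function $u$ on $G$, let
\[
\Av u=\int\chi(q)\,u(p'\delta_{R'/3}\,q)\,dq .
\]
Integration by parts gives $|\Av(Xu)|\le C|X|\sup_{B(p',R')}|u|/R'$ for $X\in\fg$. Let $D=\Av\omega$, which is $R'^{\,o(1)}$, and let $\theta=\omega-D$, which takes values in $\fw$. Averaging the Maurer--Cartan equation, we get
\begin{equation}\label{E:avg}
D[X,Y]=[DX,DY]+\Av[\theta(X),\theta(Y)]+O(R'^{\,-1/2}).
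\end{equation}
The middle term is a fixed linear combination, with coefficients in $[\fw,\fw]$, of the forms
\[
\Cov(u,v)=\Av(du\wedge dv)-\Av du\wedge\Av dv\in\textstyle\bigwedge^2\fg^* ,
\]
where $u$ and $v$ are coordinates of $y$.

\begin{claim}\label{C:divcurl}
We have $\Cov(u,v)(X,Y)=b(X,Y)+\gamma([X,Y])+O(R'^{\,-1/2})$, where $b\in\bigwedge^2(\fg/\fg^2)^*$ tends to $0$ and $\gamma\in\fg^*$ is bounded.
\end{claim}

\begin{proof}
The form $\zeta=(u-u^\rho)\,dv-(v-v^\rho)\,du^\rho$ is $O(\rho)$, and
\[
d\zeta=du\wedge dv-du^\rho\wedge dv^\rho .
\]
Moreover, $\Av du=\Av du^\rho+O(\rho/R')$, and likewise for $v$. Hence
\[
\Cov(u,v)(X,Y)=\Cov(u^\rho,v^\rho)(X,Y)-(\Av\zeta)([X,Y])+O(\rho/R').
\]
The derivatives of $y^\rho$ along $\fg^2$ are $O(1/\rho)$. So $\Cov(u^\rho,v^\rho)$ is within $O(1/\rho)$ of a form $b$ on $\fg/\fg^2$, and $b\to0$ by Lemma~\ref{L:ball}(2). Since $\Cov(u,v)$ is bounded, the restriction of $-\Av\zeta$ to $\fg^2$ is bounded. Let $\gamma$ be a bounded extension of it.
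\end{proof}

By the claim, the middle term of \eqref{E:avg} equals $b(X,Y)+\gamma([X,Y])+O(R'^{\,-1/2})$, where now $b\to0$ and the bounded map $\gamma$ take values in $[\fw,\fw]$. As $[\fw,\fw]$ is central, the pair $(D-\gamma,b)$ satisfies \eqref{E:hom} up to $O(R'^{\,-1/2})$. Lemma~\ref{L:Loj} provides an exact solution $(D_\nu,b_\nu)$ at distance $o(1)$ from it.

Finally, $\fk/\fk^2$ is the direct sum of $\fk/(\fw+\fk^2)$ and $E$. On $B(p',R')$, the first component of $f$ is within $n$ of that of $\varphi$. The second component is $y$, to which Lemma~\ref{L:ball}(2) applies. So the image of $f$ in $\fk/\fk^2$ is within $o(R')$ of an affine function whose slope is induced by $D_\nu$. Now apply Lemma~\ref{L:onto} and pass to a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Proposition~\ref{P:average}, applied to $f$ and to a quasi-inverse, shows that $\fg/\fg^2$ and $\fh/\fh^2=\fk/\fk^2$ have the same dimension. So the maps induced by $D_\nu$ on abelianisations converge to an isomorphism. Using their inverses, transport $b_\nu$ to maps $\beta_\nu\colon\bigwedge^2(\fk/\fk^2)\to[\fw,\fw]$. Then $\beta_\nu\to0$, and \eqref{E:hom} says that
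\[
D_\nu\colon\fg\to\fk_{\beta_\nu}
\]
is a homomorphism. We have $\fk_{\beta_\nu}^2\subseteq\fk^2$, with equality for large $\nu$ by lower semicontinuity of rank. Thus $D_\nu$ is onto modulo commutators, and hence onto. By Lemma~\ref{L:ideal}, it factors through $\fk'=\fg/\fr(\fg)$.

In particular $\dim\fk'\ge\dim\fk$. By symmetry the dimensions agree, and so $\fk'\cong\fk_{\beta_\nu}$ for large $\nu$. Let $O$ and $O'$ be the sets of Lie brackets on $\R^{\dim\fk}$ which are isomorphic to $\fk$ and to $\fk'$, respectively. They are orbits of the general linear group, and hence semialgebraic. We have shown that $O$ lies in the closure of $O'$. By symmetry, $O'$ lies in the closure of $O$. A nonempty semialgebraic set $S$ satisfies $\dim(\overline S\setminus S)<\dim S$ (\cite[Proposition 2.8.13]{BCR}). If the two orbits were distinct, each would therefore have smaller dimension than the other. So $\fk'\cong\fk$.

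If $\fr(\fg)=0$, then $\fg$ is a quotient of $\fh$. By Pansu's theorem (\cite{P1,P2}) the graded algebras of $\fg$ and $\fh$ are isomorphic, so $\dim\fg=\dim\fh$. Hence $\fg\cong\fh$.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Roe algebras of nilpotent groups}\label{S:Roe}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Nilpotent groups are amenable, and so they have property A. For uniformly locally finite spaces with property A, each of (1) and (2) holds if and only if the spaces are coarsely equivalent (\cite{SW}). For $\Gamma$ and $\Lambda$, this means that $G$ and $H$ are quasi-isometric. Now apply Theorem~\ref{T:A}.
\end{proof}

The same argument shows that, with no hypothesis on $\fr$, an isomorphism $\cst(\Gamma)\cong\cst(\Lambda)$ forces $\fg/\fr(\fg)\cong\fh/\fr(\fh)$.

\subsection{Examples}\label{S:examples}

Let $\ff_{d,s}$ be the free nilpotent Lie algebra of step $s\ge3$ on $d\ge2$ generators.

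\begin{lemma}\label{L:free}
The algebra $\ff_{d,s}$ is Engel-free.
\end{lemma}

\begin{proof}
Let $Y$ be an Engel vector. Its lowest homogeneous component has degree at most $s-2$. Since $[a,[b,Y]]$ is symmetric in $a$ and $b$, the vector $Y$ commutes with $[X_1,X_2]$. So its lowest component commutes with $[X_1,X_2]$ in the free Lie algebra, and is therefore proportional to it. Then $s\ge4$, and $[X_1,[X_1,Y]]$ and $[X_2,[X_2,Y]]$ are linearly independent, a contradiction.
\end{proof}

\begin{corollary}\label{C:examples}
In each of the following cases $\fr(\fg)=0$. Hence every simply connected nilpotent Lie group which is quasi-isometric to $G$ is isomorphic to $G$.
\begin{enumerate}
\item $\fg=\fk_\beta$, where $\fk$ is a product of free nilpotent algebras and algebras of step at most two. This includes the central products of free nilpotent groups with Heisenberg groups.
\item $\fg=\ff_{d,s}/I$, where $I$ is any ideal contained in $\ff_{d,s}^{\,k}$ and $k\ge(s+5)/2$.
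\end{enumerate}
\end{corollary}

\begin{proof}
(1) Products of Engel-free algebras are Engel-free, by the proof of Lemma~\ref{L:ideal}(1). Passing from $\fk$ to $\fk_\beta$ does not change the Engel vectors.

(2) Let $j=\lceil(s+3)/2\rceil$, so that $3\le j\le s$ and $j<k$. Then $\fg/\fg^{j+1}=\ff_{d,j}$ is Engel-free, and its second centre is $\ff_{d,j}^{\,j-1}$. Hence $\fw(\fg)\subseteq\fg^{j-1}$ and $\fr(\fg)\subseteq\fg^{2j-2}=0$.
\end{proof}

The ideal in (2) need not be homogeneous. For a concrete family, fix a nonzero $r_0\in\ff_{2,7}$ which is homogeneous of degree $6$. For $r_1$ of degree $7$, let $I(r_1)$ be the ideal generated by $r_0+r_1$. All the quotients $\ff_{2,7}/I(r_1)$ have the same graded algebra. The elements of degree $7$ form a space of dimension $18$, so these ideals form a family of dimension $16$. The automorphisms which are trivial modulo $\ff_{2,7}^{\,3}$ fix each of them, so the orbits of the automorphism group have dimension at most $6$. The family therefore contains a continuum of pairwise non-isomorphic algebras. The corresponding groups have the same asymptotic cone, and by Corollary~\ref{C:examples} no two of them are quasi-isometric.

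\end{document}
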